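\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem{RK}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\J}{\mathcal J}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Pointwise positivity of the non-local term]{A pointwise positivity and rigidity theorem on conformally compact Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pointwise positivity theorem for the non-local term of a conformally compact Einstein metric, in all dimensions. Wherever two complete negative Einstein pieces of the conformal infinity meet along a hypersurface, the normal component of the non-local term is non-negative. If it vanishes at one point, the whole manifold is a warped product. Over a flat ball in the conformal infinity we also bound the non-local term by an explicit universal constant, which in dimension three is the sharp Kraus--Nehari constant. The proofs need only completeness and a lower Ricci bound in the interior.
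\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Throughout the paper $(X^{n+1},g^+)$, $n\ge2$, is a smooth, complete, connected manifold with
$$\Ric[g^+]\ge -n\,g^+ .$$
We prescribe only a part of its conformal infinity. Nothing is assumed about the topology of $X$ or about the rest of its ends.

\begin{defi}\label{part}
A smooth Riemannian manifold $(M^n,h)$, possibly incomplete or disconnected, is \emph{part of the conformal infinity} of $X$ if the following holds. For some neighborhood $U$ of $\{0\}\times M$ in $[0,\infty)\times M$, the \emph{collar} $U\cap\{r>0\}$ is embedded in $X$ as an open set, and there
$$g^+=r^{-2}\bar g,\qquad \bar g=dr^2+h_r ,$$
where $h_r$ is of class $C^2$ on $U$ and
\begin{equation}\label{second}
h_r=h+r^2g^{(2)}+o(r^2),\qquad \tr_hg^{(2)}=-J[h],\qquad J[h]:=\frac{R[h]}{2(n-1)} .
\end{equation}
\end{defi}

All remainders are understood to be locally uniform on $M$. We call $g^+$ conformally compact Einstein (CCE) along $M$ if moreover $\Ric[g^+]=-ng^+$ and $h_r$ has the Fefferman--Graham expansion \cite{FG}
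\begin{equation}\label{FGexp}
h_r=h+g^{(2)}r^2+\cdots(\text{even powers})+\mathcal O\,r^n\log r+g^{(n)}r^n+o(r^n).
\end{equation}
The trace condition in \eqref{second} is then automatic. The coefficients of order below $n$, the tensor $\mathcal O$ and the trace of $g^{(n)}$ are computed locally from $h$. The trace-free part of $g^{(n)}$ depends on all of $X$. This non-local term is the stress tensor of the AdS/CFT correspondence, and its control is a central difficulty in the compactness program of Chang and Ge \cite{CG4,CG}.

In that program the non-local term is controlled indirectly, by a blow-up argument and a rigidity theorem. Hyperbolic space is the only CCE filling of the round sphere \cite{Q,DJ,LQS}. For the conformal infinity $\R^n$, rigidity was proved under curvature decay assumptions in \cite{CG4,CG,LW}. These assumptions were recently removed for $n=3$ by Loren \cite{Lo} and by Mazurowski, Wang, Yao and Zhou \cite{MWYZ}. All these results concern the whole round sphere, or the sphere with one point deleted.

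Our aim is to show that these rigidity statements are the equality case of a pointwise inequality, and that the inequality holds for a much larger class of conformal infinities, which need not be conformally flat or of positive Yamabe type.

\begin{defi}\label{chamber}
A \emph{chamber} $(\Omega,\rho)$ is a connected open set $\Omega\subset M$ with a smooth function $\rho>0$ on it, such that $k=\rho^{-2}h$ is complete, has Ricci curvature bounded below, and satisfies $R[k]\ge-n(n-1)$.

Two disjoint chambers $(\Omega_\pm,\rho_\pm)$ \emph{meet at} $x_0\in M$ if, on some neighborhood of $x_0$, there is a smooth function $s$ with
$$s(x_0)=0,\qquad |\nabla s|_h=1,\qquad \Omega_\pm=\{\pm s>0\},\qquad \rho_\pm=\pm s .$$
We then write $\nu=\nabla s$ and $k_\pm=\rho_\pm^{-2}h$.
\end{defi}

The condition $|\nabla s|_h=1$ is the usual choice of a geodesic representative in $[h]$. The simplest example is a pair of complementary half-spaces with their Poincar\'e metrics. Others are smooth doubles of $n$-dimensional CCE manifolds and, more generally, the two sides of the singular hypersurface of a closed almost Einstein manifold \cite{Go}. The \emph{suspension} of a manifold $(N,k)$ is $\R\times N$ with the metric $dt^2+\cosh^2t\;k$.

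Here is the main result.

\begin{theo}\label{main}
Let $(M,h)$ be part of the conformal infinity of $X$, and let two chambers meet at $x_0$. Assume one of the following.
\begin{enumerate}
\item $g^+$ is CCE along $M$, and $k_\pm$ are Einstein near $x_0$. Put $\tau=g^{(n)}(\nu,\nu)$.
\item More generally, $h_r(\nu,\nu)=1+\tau r^n+o(r^n)$ near $x_0$, with $\tau$ continuous.
\end{enumerate}
Then
$$\tau(x_0)\ge0 .$$
If $\tau(x_0)=0$, then $(X,g^+)$ is isometric to the suspension of $(\Omega_+,k_+)$.
\end{theo}

The inequality is sharp: the suspension of a CCE manifold with smooth double has $\tau\equiv0$, see \eqref{susp}. Unlike a positive mass theorem, Theorem \ref{main} involves no integration over the boundary. The two chambers may touch along an arbitrarily small window, and a single number at a single point decides the rigidity.

\begin{coro}\label{cor}
Let $g^+$ be CCE along $M$.
\begin{enumerate}
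\item Suppose $M$ is an open subset of the flat $\R^n$ containing $\{x_1\ne0\}$ and the origin. Then $g^{(n)}_{11}(0)\ge0$, and equality forces $X=\Hy^{n+1}$.
\item Suppose $M=N^m\times\Sp^l$ with the product metric, where $m,l\ge1$ and $N$ is closed and connected with $\Ric[g_N]=-(m-1)g_N$. Let
$$g_0=dt^2+\cosh^2t\;g_N+\sinh^2t\;g_{\Sp^l}.$$
Then either $g^+$ is isometric to $g_0$, or $g^{(n)}-g_0^{(n)}$ is positive definite on $T\Sp^l$ at every point of $M$.
\end{enumerate}
\end{coro}

If $M$ is all of $\R^n$, then (1) applies in every direction. Since $g^{(n)}$ is trace-free, equality holds, and one recovers the Liouville theorem of \cite{CG} for metrics with the regularity \eqref{FGexp}. In (2) with $N=\Sp^1$, the fillings include the AdS-Schwarzschild metrics. The statement says that every non-hyperbolic filling, with or without symmetry, has strictly greater pressure than the hyperbolic one at every point and in every direction of the sphere.

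When the pieces on the two sides are not complete, the same method gives a quantitative bound. Put
$$I_n=\int_0^\pi\sin^{n+1}\theta\,d\theta,\qquad c_n=\inf_{0<t<1}\frac{(1-t^2)^{-n/2}-1}{t^n},\qquad C_n=\frac{2^{n+2}c_n}{nI_n}.$$
Thus $c_n<2^n$, $c_2=1$ and $C_2=6$.

\begin{theo}\label{nehari}
Let the flat ball $B(0,R)\subset\R^n$ be part of the conformal infinity of $X$, with $h_r=|dx|^2+r^nT+o(r^n)$ and $T$ continuous. Then
$$T(0)\ge-C_nR^{-n}|dx|^2 .$$
In particular, if $g^+$ is CCE along the ball, the eigenvalues of $g^{(n)}(0)$ lie between $-C_nR^{-n}$ and $(n-1)C_nR^{-n}$.
\end{theo}

To explain where these statements come from, we recall two classical facts, due to Lavrentiev and to Kraus and Nehari.

\begin{thmA}[see \cite{Gol,Ne}]
\begin{enumerate}
\item Let $\Omega_\pm\subset\mathbb C$ be disjoint simply connected domains with Poincar\'e metrics $\rho_\pm^{-2}|dz|^2$. Then $|z-w|^2\ge4\rho_+(z)\rho_-(w)$ for $z\in\Omega_+$ and $w\in\Omega_-$.
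\item The Schwarzian derivative of a univalent function $F$ on the unit disc satisfies $|S_F(0)|\le6$, with equality for the Koebe function.
\end{enumerate}
\end{thmA}

A univalent function makes the flat disc part of the conformal infinity of $\Hy^3$, with $g^{(2)}=-\operatorname{Re}(S_F\,dz^2)$. So Theorem \ref{nehari} contains Theorem A(2), and $C_2$ is optimal. The key step of this paper is Theorem \ref{lav}, which extends Theorem A(1), with the same constant, to every $X$ and every conformal infinity. The Euclidean distance is replaced by the renormalized distance through $X$. We then let the two points approach $x_0$ from opposite sides.

Theorem \ref{lav} is also a local and quantitative form of the connectedness theorem of Witten--Yau \cite{WY} and Cai--Galloway \cite{CaG}. Its proof follows the classical pattern of second variation and Busemann functions used in \cite{Ka,CaG}; a different characterization of the suspension is due to X.~Wang \cite{Wa}. Renormalized lengths of geodesics are studied in \cite{GGSU}. The idea that the absence of shortcuts through the interior gives a sign to the stress tensor comes from the Lorentzian theory \cite{PSW,KW}.

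Section \ref{prelim} introduces the renormalized distance and the test functions. Section \ref{rigid} contains the distance inequality and the proofs of Theorem \ref{main} and Corollary \ref{cor}. Theorem \ref{nehari} is proved in Section \ref{bound}.

\section{Preliminaries}\label{prelim}

\subsection{The renormalized distance}

We write $d$ for the distance of $g^+$ and $(r,x)$ for points of the collar. We may assume that the collar contains the vertical segment below each of its points. For $p\in X$ and distinct $x,y\in M$ define
\begin{align*}
b_x(p)&=\liminf_{q\to x}\,\bigl[d(p,q)+\log r(q)\bigr],\\
\Phi(x,y)&=\liminf_{p\to x,\;q\to y}\bigl[d(p,q)+\log r(p)+\log r(q)\bigr],\qquad \delta=e^{\Phi/2}.
\end{align*}
In the upper half-space model of $\Hy^{n+1}$ one has $\delta(x,y)=|x-y|$. Vertical segments have unit speed in the parameter $\log r$. Hence
\begin{equation}\label{mono}
d(p,q)+\log r(q)\ \text{ does not increase when $q$ is lowered vertically.}
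\end{equation}

A \emph{box} around $x\in M$ is a subset $(0,r_0]\times K$ of the collar, where $K$ is a compact neighborhood of $x$. The Hessian of $-\log r$ for $g^+$ is
\begin{equation}\label{hess}
A=r^{-2}\bigl(h_r-\tfrac r2\partial_rh_r\bigr),
\end{equation}
and we always take $r_0$ so small that $A\ge0$ in the box.

\begin{lemm}\label{box}
Given a box around $x$, there is $c>0$ such that, for $p$ close enough to $x$, every curve from $p$ of length less than $\log(c/r(p))$ stays in the box. Consequently $b_x(p)$ and $\Phi(x,y)$ are finite. They are lower semicontinuous in $x$ and $y$, and $b_x$ is $1$-Lipschitz on $X$.
\end{lemm}

\begin{proof}
As long as a unit speed curve from $p$ stays in the box, we have $r(p)e^{-\sigma}\le r\le r(p)e^{\sigma}$ at time $\sigma$. Its $\bar g$-length up to that time is therefore at most $r(p)e^\sigma$. Leaving the box requires a definite $\bar g$-length $c$. This proves the first claim and bounds $b_x(p)$ from below. Two disjoint boxes bound $\Phi$ from below. The upper bounds follow from \eqref{mono}, and the remaining claims from the definitions.
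\end{proof}

\begin{lemm}\label{semi}
Let $a\mapsto x_a$ be a smooth curve in $M$ along which $h_r(\dot x_a,\dot x_a)=1+\tau r^n+o(r^n)$, with $\tau$ continuous. Then, as $a\downarrow0$,
$$\Phi(x_a,x_{-a})\le2\log(2a)+\tfrac12I_n\,\tau(x_0)\,a^n+o(a^n).$$
\end{lemm}

\begin{proof}
The curve $\theta\mapsto(a\sin\theta,\,x_{a\cos\theta})$, $0<\theta<\pi$, has speed
$$\frac{\bigl(1+(\tau(x_0)+o(1))\,a^n\sin^{n+2}\theta\bigr)^{1/2}}{\sin\theta}\le\frac1{\sin\theta}+\frac12(\tau(x_0)+o(1))\,a^n\sin^{n+1}\theta .$$
Integrate over $[\theta_0,\pi-\theta_0]$, add $2\log(a\sin\theta_0)$, and let $\theta_0\to0$.
\end{proof}

\subsection{Admissible functions}

For a smooth function $\rho=e^\phi>0$ put $\J(\rho)=J[\rho^{-2}h]$. The conformal change formula reads
\begin{equation}\label{conf}
\J(\rho)=\rho^2\Bigl(J[h]+\Delta_h\phi-\frac{n-2}2|\nabla\phi|_h^2\Bigr)=J[h]\rho^2+\rho\Delta_h\rho-\frac n2|\nabla\rho|_h^2 .
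\end{equation}
With $k=\rho^{-2}h$ and $w>0$, the same formula gives
\begin{equation}\label{conf2}
\J(w\rho)=J[k]w^2+w\Delta_kw-\frac n2|\nabla w|_k^2 .
\end{equation}

We call a continuous function $\rho$ a \emph{barrier at} $x$ if there is a smooth positive function $\tilde\rho\le\rho$ near $x$ with $\tilde\rho(x)=\rho(x)$ and $\J(\tilde\rho)(x)\ge-n/2$. A continuous function $\rho\ge0$ on $M$, not identically zero, is \emph{admissible} if it has compact support and is a barrier wherever it is positive.

\begin{lemm}\label{approx}
If $(\Omega,\rho)$ is a chamber, there are admissible functions $\rho_j\le\rho$, supported in $\Omega$, which converge to $\rho$ pointwise on $\Omega$.
\end{lemm}

\begin{proof}
A complete manifold with Ricci curvature bounded below has a smooth proper function $f\ge0$ with bounded gradient and Laplacian \cite[Chapter I, Theorem 4.2]{SY}. Take such an $f$ on $(\Omega,k)$. Let $\chi:\R\to[0,1]$ be smooth, compactly supported and equal to $1$ near $0$, and put $w_j=\chi(f/j)$. By \eqref{conf2}, $\J(w_j\rho)\ge-\frac n2(1+C/j)$ where $w_j>0$. Since $\J$ is homogeneous of degree two, $\rho_j=(1+C/j)^{-1/2}w_j\rho$ is admissible for large $j$.
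\end{proof}

\section{Positivity and rigidity}\label{rigid}

We begin by estimating the renormalized distance between two disjoint parts of the conformal infinity.

\begin{theo}\label{lav}
Let $\rho_\pm$ be admissible functions with disjoint supports, or the functions of two disjoint chambers. Then, wherever both factors are positive,
\begin{equation}\label{laveq}
\delta(x,y)^2\ge4\rho_+(x)\rho_-(y).
\end{equation}
For two disjoint chambers one of the following holds.
\begin{enumerate}
\item[(a)] For every compact $K\subset\Omega_+$ there is $c>0$ such that $\delta^2\ge4(1+c)\rho_+\rho_-$ on $K\times\Omega_-$.
\item[(b)] $X$ is isometric to the suspension of $(\Omega_+,k_+)$.
\end{enumerate}
\end{theo}

On a closed component of $M$ with $R[h]\ge0$ every positive constant is admissible. So \eqref{laveq} shows that $M$ has no other component, which is the theorem of \cite{WY,CaG}.

\begin{proof}
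The proof has five steps. Inner products and covariant derivatives in $X$ refer to $g^+$.

\medskip
\noindent{\sl Step 1. The boundary term in the second variation.}

Let $\phi$ be smooth near $x\in M$. Consider a sequence of unit speed geodesic segments which start outside a fixed box around $x$ and end at points $q\to x$. Write $r=r(q)$, let $\Sigma$ be the level set of $r$ through $q$, and let $u$ be the final velocity. Assume that
\begin{equation}\label{first}
\langle u,E\rangle=d\phi(E)\qquad\text{for all }E\in T_q\Sigma .
\end{equation}
We claim that for any orthonormal basis $v_1,\dots,v_n$ of $u^\perp$ there are curves $c_i$ in $\Sigma$ through $q$, such that $c_i'(0)$ projects to $v_i$ and
\begin{equation}\label{end}
\sum_{i=1}^n\Bigl(\langle\nabla_{c_i'}c_i',u\rangle-(\phi\circ c_i)''\Bigr)(0)=-n-r^2e^{-2\phi(x)}\J(e^\phi)(x)+o(r^2).
\end{equation}

Let $e_0=-r\partial_r$, and let $\alpha$ be the angle between $u$ and $e_0$. By \eqref{first}, $\sin\alpha=r|\nabla\phi|_h(x)+o(r)$. Suppose $\cos\alpha\le-\frac12$. Along the reversed geodesic $-\log r$ is convex by \eqref{hess}, so it grows at rate at least $\frac12$ while the geodesic is in the box. That part has $\bar g$-length at most $2r$, so the geodesic never leaves the box, a contradiction. Hence
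$$\cos\alpha=1-\tfrac12r^2|\nabla\phi|_h^2(x)+o(r^2).$$

Choose $a_i$ so that $E_i=v_i+a_iu$ is tangent to $\Sigma$. Then $\sum a_i^2=\tan^2\alpha$, and the vectors $E_i/r$ are $h$-orthonormal up to $o(1)$. Let $c_i$ be the geodesic of $\Sigma$ with initial velocity $E_i$. Then $\nabla_{c_i'}c_i'=-A(E_i,E_i)e_0$ at $q$. From \eqref{second} and \eqref{hess},
$$\sum_iA(E_i,E_i)=n+\tan^2\alpha+r^2J[h](x)+o(r^2).$$
Also $\sum_i(\phi\circ c_i)''(0)=r^2\Delta_h\phi(x)+o(r^2)$. Multiplying the first sum by $-\cos\alpha$, subtracting the second and using \eqref{conf} gives \eqref{end}.

We will combine \eqref{end} with the following standard estimate. Let $v_i$ be a parallel orthonormal normal frame along a geodesic of length $L$, and let $f''=f$, $f(0)=1$, $f(L)=\beta$. Since $\Ric\ge-n$, the index forms satisfy
\begin{equation}\label{index}
\sum_iI(fv_i,fv_i)\le n\int_0^L(f'^2+f^2)=n\Bigl((1+\beta^2)\coth L-\frac{2\beta}{\sinh L}\Bigr).
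\end{equation}
For $\beta=1$ the right side is $2n\tanh(L/2)$.

\medskip
\noindent{\sl Step 2. Let $x\ne y$, and let $\rho_+$ be a barrier at $x$ and $\rho_-$ a barrier at $y$. If $\delta^2/(\rho_+\rho_-)$ has a local minimum at $(x,y)$, then this minimum is at least $4$.}

Let $\phi_\pm$ be the logarithms of the smooth support functions. After subtracting fourth powers of the distances from $x$ and $y$, we may assume that $\Phi(x',y')-\phi_+(x')-\phi_-(y')$ has a strict local minimum at $(x,y)$. For small $\epsilon>0$ put
$$p=(\epsilon\rho_+(x),x'),\qquad q=(\epsilon\rho_-(y),y'),$$
$$\Phi_\epsilon(x',y')=d(p,q)+\log r(p)+\log r(q).$$
The lower limit of $\Phi_\epsilon$ along any convergent sequence with $\epsilon\to0$ is at least the value of $\Phi$ at the limit point. By \eqref{mono}, equality holds along some sequence converging to $(x,y)$. Use the values of $\epsilon$ from this sequence and minimize $\Phi_\epsilon-\phi_+-\phi_-$ over a small compact neighborhood of $(x,y)$. The minimum points converge to $(x,y)$, and the values of $\Phi_\epsilon$ at them converge to $\Phi(x,y)$.

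Join the corresponding points $p,q$ by a minimizing geodesic. Its length $L$ satisfies
$$e^{-L}=\epsilon^2\,\frac{\rho_+(x)\rho_-(y)}{\delta(x,y)^2}+o(\epsilon^2).$$
The first variation gives \eqref{first} at both ends. For each $i$, take a variation whose normal part is the parallel field $v_i$ and whose end curves are those of Step 1. The second derivative of the length minus $\phi_++\phi_-$ is non-negative. Summing over $i$ and using \eqref{end}, \eqref{index} and $\J\ge-n/2$, we get
\begin{align*}
0&\le2n\tanh(L/2)-2n+n\epsilon^2+o(\epsilon^2)\\
&=n\epsilon^2\Bigl(1-\frac{4\rho_+(x)\rho_-(y)}{\delta(x,y)^2}\Bigr)+o(\epsilon^2).
\end{align*}
This proves the claim.

For admissible functions with disjoint supports, $4\rho_+\rho_-/\delta^2$ is upper semicontinuous on the product of the supports. It attains a positive maximum, which is at most $1$ by the claim. This gives \eqref{laveq}, and Lemma \ref{approx} extends it to chambers. In the rest of the proof $(\Omega_\pm,\rho_\pm)$ are chambers.

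\medskip
\noindent{\sl Step 3. Two Busemann functions.}

For a collar point $q=(r,x)$ over $\Omega_\pm$ put $\ell_\pm(q)=\log(2\rho_\pm(x)/r)$. Define on $X$
\begin{equation}\label{psi}
\psi_\pm(p)=\sup_q\bigl[\ell_\pm(q)-d(p,q)\bigr]=\sup_{x\in\Omega_\pm}\bigl[\log2\rho_\pm(x)-b_x(p)\bigr].
\end{equation}
The two suprema agree by \eqref{mono}. Since $\Phi(x,y)\le b_x(p)+b_y(p)$, inequality \eqref{laveq} gives
$$v:=-\psi_+-\psi_-\ge0 .$$
In particular $\psi_\pm$ are finite and $1$-Lipschitz. We claim that
\begin{equation}\label{sub}
\Delta\psi_\pm\ge n\tanh\psi_\pm
\end{equation}
in the viscosity sense.

By Lemma \ref{approx}, $\psi_\pm$ are locally uniform limits of functions $\psi$ defined by \eqref{psi} from admissible functions $\rho$. So it suffices to treat such a $\psi$. Let $\varphi$ be smooth, and let $\psi-\varphi$ have a local maximum at $p$. The second supremum in \eqref{psi} is attained at some $x$ with $\rho(x)>0$. Let $e^\phi$ be a support function for $\rho$ at $x$. Then $b_{x'}(p')+\varphi(p')-\phi(x')$ has a local minimum at $(p,x)$, which we make strict as before.

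As in Step 2, we find $\epsilon\to0$ and local minima $(p',q)\to(p,x)$ of $d(p',q)+\varphi(p')-\phi(x')$, where $q=(\epsilon\rho(x),x')$. The distance $L=d(p',q)$ satisfies $\epsilon e^L\to2e^{-\psi(p)}$. Moving $p'$ along a minimizing geodesic to $q$ shows that $\nabla^2\varphi(p')\ge0$ in that direction. In the other directions we use the normal fields $fv_i$ of \eqref{index} with $\beta=\lambda e^L$, where $\lambda$ is fixed. The end curves are geodesics at $p'$, and at $q$ they are the curves $c_i$ traversed $\beta$ times as fast. Then
$$0\le\Delta\varphi(p')+n\Bigl((1+\beta^2)\coth L-\frac{2\beta}{\sinh L}\Bigr)+\beta^2\Bigl(-n+\frac n2\epsilon^2+o(\epsilon^2)\Bigr).$$
In the limit,
$$0\le\Delta\varphi(p)+n\bigl(1-4\lambda+2\lambda^2(1+e^{-2\psi(p)})\bigr).$$
The choice $\lambda=(1+e^{-2\psi(p)})^{-1}$ gives $\Delta\varphi(p)\ge n\tanh\psi(p)$, which proves \eqref{sub}.

For the Laplacian with a continuous right side, viscosity subsolutions are distributional subsolutions \cite{Is}. Since $\tanh$ is odd and $1$-Lipschitz, \eqref{sub} yields $\Delta v\le nv$. By the strong maximum principle, either $v>0$ on $X$ or $v\equiv0$.

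\medskip
\noindent{\sl Step 4. If $v>0$, then (a) holds.}

Otherwise there are collar points $p_j\to x\in\Omega_+$, and collar points $q_j$ over $\Omega_-$, with
$$d(p_j,q_j)\le\ell_+(p_j)+\ell_-(q_j)+o(1).$$
For $z$ on a minimizing geodesic from $p_j$ to $q_j$, \eqref{psi} gives
\begin{equation}\label{along}
\psi_+(z)\ge\ell_+(p_j)-d(p_j,z),\qquad\psi_-(z)\ge d(p_j,z)-\ell_+(p_j)-o(1).
\end{equation}
Thus $v\le o(1)$ on the whole geodesic.

Fix a box around $x$ lying over $\Omega_+$; it does not contain $q_j$. By Lemma \ref{box}, the geodesic has a point $z_j$ in the box with $d(p_j,z_j)=\log(c/r(p_j))-1$. By \eqref{along}, $\psi_-(z_j)$ is bounded below. On the other hand
$$\psi_-(z_j)\le-\psi_+(z_j)\le-\ell_+(z_j)\le\log r(z_j)+C .$$
So $r(z_j)$ is bounded away from zero, and a subsequence of $z_j$ converges in $X$. At the limit $v=0$, a contradiction.

\medskip
\noindent{\sl Step 5. If $v\equiv0$, then (b) holds.}

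Put $t=\psi_+=-\psi_-$. By \eqref{sub}, $\Delta t=n\tanh t$, so $t$ is smooth. By \eqref{mono}, almost optimal points $q$ in \eqref{psi} can be taken arbitrarily far from $p$. A limit of minimizing geodesics to such points is a ray along which $t$ grows at unit speed. Hence $|\nabla t|=1$, and Bochner's formula gives
$$0=|\nabla^2t|^2+\frac n{\cosh^2t}+\Ric(\nabla t,\nabla t)\ge|\nabla^2t|^2-\frac{(\Delta t)^2}n\ge0 .$$
So $\nabla^2t=\tanh t\,(g^+-dt^2)$. Therefore $X$ is the suspension of the complete connected manifold $N=\{t=0\}$.

To identify $N$, we show that
\begin{equation}\label{asym}
t(p)-\ell_+(p)\to0\qquad\text{as }p\to x\in\Omega_+ .
\end{equation}
In a box around $x$ lying over $\Omega_+$ we have $\ell_+\le t\le-\log r+C$; the upper bound follows by moving vertically to the top of the box. Given $\eta\in(0,1)$, choose $q$ with $t(p)\le\ell_+(q)-d(p,q)+\eta$. At time $\sigma$ along a minimizing geodesic from $p$ to $q$ we have $t\ge t(p)+\sigma-1$. So $r\le C'e^{-t(p)-\sigma}$ as long as the geodesic stays in the box, and this part has $\bar g$-length $o(1)$ as $p\to x$. Hence the whole geodesic lies in the box, $q\to x$, and $d(p,q)\ge\log(r(p)/r(q))$. It follows that $t(p)\le\ell_+(p)+\eta+o(1)$, which proves \eqref{asym}.

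The metric $\tilde g=(\cosh t)^{-2}g^+$ is the product metric on $(-\frac\pi2,\frac\pi2)\times N$. In the collar it equals $(r\cosh t)^{-2}\bar g$. By \eqref{asym} it extends to a continuous Riemannian metric up to $\Omega_+$, where it induces $k_+$. Passing to the metric completion of $\tilde g$, we see that $(\Omega_+,k_+)$ is identified with an open subset of $\{\frac\pi2\}\times N$, by a map which preserves lengths of curves. As $k_+$ is complete and $N$ is connected, this subset is all of $N$, and the map is an isometry.
\end{proof}

We can now prove the main result.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Near $x_0$ we use Fermi coordinates $(s,x')$ centered at $x_0$, so that $h=ds^2+\gamma_s$ and $\nu=\partial_s$.

\medskip
\noindent{\sl Step 1. Assumption (1) implies assumption (2).}

Since $|\nabla s|_h=1$, the Einstein constant of $k_\pm=\sigma^{-2}(d\sigma^2+\gamma_{\pm\sigma})$ is $-(n-1)$. So its suspension is Einstein with constant $-n$. In the variables $r=\sigma/\cosh t$ and $s=\pm\sigma\tanh t$, with $t>0$, the suspension is
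\begin{equation}\label{susp}
r^{-2}\bigl(dr^2+ds^2+\gamma_{\pm\sqrt{r^2+s^2}}\bigr).
\end{equation}
This metric is in normal form, its compactification is smooth up to $r=0$ where $s\neq0$, and its boundary metric is $h$. Hence, for $s\ne0$, its locally determined coefficients are those in \eqref{FGexp}. So $\mathcal O=0$ and $g^{(j)}(\nu,\nu)=0$ for $0<j<n$. By continuity the same holds for $s=0$.

\medskip
\noindent{\sl Step 2. The inequality.}

Let $x_a$ be the point $(s,x')=(a,0)$. By \eqref{laveq}, $\Phi(x_a,x_{-a})\ge2\log(2a)$. Lemma \ref{semi} gives $\tau(x_0)\ge0$.

\medskip
\noindent{\sl Step 3. A Hopf barrier.}

Write $\Delta_h=\partial_s^2+\mu\,\partial_s+\Delta_{\gamma_s}$. By \eqref{conf}, the scalar curvature bounds for $k_\pm$ say that $J[h]s^2+s\mu\ge0$ for both signs of $s$. Hence $\mu=O(s)$. For $\Lambda\ge1$ and small $\eta>0$ put
$$Q=\{0<s<\eta,\ |x'|<\eta\},\qquad\zeta=s^n\bigl(\eta^2-2|x'|^2+\Lambda s^2\bigr).$$
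Since $\Delta_{k_+}=s^2\Delta_h-(n-2)s\partial_s$, we find
$$\Delta_{k_+}\zeta-n\zeta=s^{n+2}\bigl((2n+6)\Lambda+O(1)+O(\Lambda s^2)\bigr),$$
with constants independent of $\Lambda$ and $\eta$. Fix $\Lambda$ large and then $\eta$ small, so that this is at least $s^{n+2}$ on $Q$. Let $\rho_\epsilon=s(1+\epsilon\zeta)$. By \eqref{conf2} and $2n\ge n+2$,
$$\J(\rho_\epsilon)\ge-\frac n2+\epsilon s^{n+2}-C\epsilon^2s^{2n}\ge-\frac n2\qquad\text{on }Q$$
for all small $\epsilon>0$.

\medskip
\noindent{\sl Step 4. Rigidity.}

Suppose that $X$ is not isometric to the suspension of $(\Omega_+,k_+)$. Then alternative (a) of Theorem \ref{lav} holds. The set $\partial Q\cap\{\zeta>0\}$ stays away from $\{s=0\}$, so its closure is a compact subset of $\Omega_+$. Use (a) on this set and \eqref{laveq} on the rest of $\partial Q\cap\{s>0\}$. On $\{s=0\}$ we have $\rho_\epsilon=0$. Thus, for $\epsilon$ small,
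\begin{equation}\label{improved}
\delta(x,y)^2\ge4\rho_\epsilon(x)\rho_-(y)
\end{equation}
for all $x\in\partial Q$ and $y\in\Omega_-$.

Let $\rho_j\le\rho_-$ be the functions of Lemma \ref{approx}. The function $4\rho_\epsilon\rho_j/\delta^2$ attains its maximum on $\overline Q\times\operatorname{supp}\rho_j$, a compact set disjoint from the diagonal. A maximum greater than $1$ would occur at a point with $x\in Q$ and $\rho_j(y)>0$. This is excluded by Step 2 in the proof of Theorem \ref{lav}. Letting $j\to\infty$, we obtain \eqref{improved} on $Q\times\Omega_-$. In particular
$$\Phi(x_a,x_{-a})\ge2\log(2a)+\log(1+\epsilon\eta^2a^n).$$
Lemma \ref{semi} now gives $\tau(x_0)\ge2\epsilon\eta^2/I_n>0$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
For (1), take the two half-spaces as chambers, with $\rho_\pm=\pm x_1$. The suspension of $\Hy^n$ is $\Hy^{n+1}$.

For (2), fix $x_0=(z_0,\omega_0)$ and a unit vector $e\in T_{\omega_0}\Sp^l$. Put $\rho(z,\omega)=\langle e,\omega\rangle=\sin\theta$, with $|\theta|\le\pi/2$. On each of the sets $\{\pm\rho>0\}$, the metric $\rho^{-2}h$ is the complete Einstein metric $g_{\Hy^l}+\cosh^2\!D\;g_N$, where $D$ is the distance from a point of $\Hy^l$. Its suspension is $g_0$.

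Near $x_0$ put $s=2\tan(\theta/2)$, and replace $h$ by a conformal metric equal to $(s/\rho)^2h$ there. Then $|\nabla s|=1$, the two chambers meet at $x_0$, and $g_0^{(n)}(\nu,\nu)=0$ by \eqref{susp}. A change of representative multiplies the difference $g^{(n)}-g_0^{(n)}$ by a positive function. So Theorem \ref{main} gives $(g^{(n)}-g_0^{(n)})(e,e)>0$ at $x_0$, unless $g^+$ is isometric to $g_0$. \qed

\section{A universal bound for the non-local term}\label{bound}

\noindent{\bf Proof of Theorem \ref{nehari}.}
After scaling $(r,x)$ and rotating, it suffices to prove $T_{11}(0)\ge-C_n$ when $R=1$. We apply \eqref{laveq} to the two half-balls.

\medskip
\noindent{\sl Step 1. Two explicit barriers.}

Let $H=4(1-|x|^2)^{-2}|dx|^2$. On the half-ball $\{x_1>0\}$ let $\sigma$ be the $H$-distance from $\{x_1=0\}$, so that $\sinh\sigma=2x_1/(1-|x|^2)$. Put $t=\tanh\sigma$ and $z=1-t^2$. For
$$\rho=\tfrac12(1-|x|^2)f(\sigma),\qquad u=f'/f,$$
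we have $\rho^{-2}|dx|^2=f^{-2}H$. Since $\Delta_H\sigma=(n-1)t$, formula \eqref{conf2} gives $\J(\rho)+\frac n2=f^2E$, where
$$E=u'+(n-1)tu-\frac{n-2}2u^2+\frac n2(f^{-2}-1).$$

For $f_0=t$ we have $u=z/t$, and $E=\frac32(n-2)z\ge0$.

Next let $f_1=q^{1/n}\sinh\sigma$, where $q=(1+c_nt^n)^{-1}$, and put $p=1-q$. Then
$$u=\frac{1-pz}t,\qquad u'=-\frac z{t^2}\bigl(1+npqz-p(1+t^2)\bigr),\qquad f_1^{-2}=\frac{zq^{-2/n}}{t^2}.$$
Substituting,
$$\frac{t^2}zE=\frac n2\bigl(q^{-2/n}-1\bigr)+p\bigl(1+(n-2)z\bigr)-pz\Bigl(nq+\frac{n-2}2p\Bigr).$$
The first term is at least $-\log q\ge p$, and the last bracket is at most $n$. So the right side is at least $2p(1-z)$, and again $E\ge0$.

\medskip
\noindent{\sl Step 2. An admissible function.}

If $n=2$, take $f=f_0$. If $n\ge3$, the infimum defining $c_n$ is attained at some $t_n\in(0,1)$. The definition of $c_n$ says that $f_1\ge f_0$, with equality at $t_n$. Take $f=f_1$ for $t\le t_n$ and $f=f_0$ for $t\ge t_n$. At the junction, $f_0$ provides a support function. Thus $\rho$ is a barrier at every point of the half-ball.

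In both cases $f$ is increasing and $f\le\min(\sinh\sigma,1)$. Hence $\rho\le\min\bigl(x_1,\frac12(1-|x|^2)\bigr)$, and $\rho$ extends continuously by zero to $\R^n$. At $x=ae_1$ we have $t=2a/(1+a^2)$, so
$$\rho(ae_1)=a\Bigl(1-\frac{2^nc_n}n\,a^n+o(a^n)\Bigr).$$

For small $\eta>0$, the function $(1-2\eta)\,\rho\bigl((x-\eta e_1)/(1-2\eta)\bigr)$ is admissible and supported in the open half-ball. Apply \eqref{laveq} to it and to its reflection in $\{x_1=0\}$, and let $\eta\to0$. This gives $\delta(ae_1,-ae_1)\ge2\rho(ae_1)$, that is,
$$\Phi(ae_1,-ae_1)\ge2\log(2a)-\frac{2^{n+1}c_n}n\,a^n+o(a^n).$$
Comparison with Lemma \ref{semi} yields $T_{11}(0)\ge-C_n$.

In the CCE case the locally determined coefficients vanish because $h$ is flat. So $T=g^{(n)}$ is trace-free, and the upper bound follows from the lower one. \qed

\begin{RK}
We close with what is not proved here.
\begin{enumerate}
\item For $n\ge3$ we do not expect $C_n$ to be optimal. A natural candidate for the role of the Koebe function is the hyperbolic black hole with conformal infinity $(\R/\pi\mathbb Z)\times\Hy^{n-1}$, which contains a conformal copy of the ball as a dense open set.
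\item Away from the equality case, our estimates do not bound the curvature deep inside $X$. They do not exclude interior blow-up, and so they do not settle the existence problem for CCE fillings in high dimensions raised in \cite{CG}.
\end{enumerate}
\end{RK}

\begin{thebibliography}{99}

\bibitem{CaG} M. Cai and G. J. Galloway, {\sl Boundaries of zero scalar curvature in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999), 1769--1783.

\bibitem{CG4} S.-Y. A. Chang and Y. Ge, {\sl On the problem of filling by a Poincar\'e-Einstein metric in dimension 4}, arXiv:2509.18430.

\bibitem{CG} S.-Y. A. Chang and Y. Ge, {\sl A rigidity theorem on conformally compact Einstein manifolds in high dimensions}, arXiv:2601.21441.

\bibitem{DJ} S. Dutta and M. Javaheri, {\sl Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010), 525--538.

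\bibitem{FG} C. Fefferman and C. R. Graham, {\sl The ambient metric}, Annals of Mathematics Studies 178, Princeton University Press, 2012.

\bibitem{Gol} G. M. Goluzin, {\sl Geometric theory of functions of a complex variable}, Transl. Math. Monographs 26, Amer. Math. Soc., 1969.

\bibitem{Go} A. R. Gover, {\sl Almost Einstein and Poincar\'e-Einstein manifolds in Riemannian signature}, J. Geom. Phys. 60 (2010), 182--204.

\bibitem{GGSU} C. R. Graham, C. Guillarmou, P. Stefanov and G. Uhlmann, {\sl X-ray transform and boundary rigidity for asymptotically hyperbolic manifolds}, Ann. Inst. Fourier 69 (2019), 2857--2919.

\bibitem{Is} H. Ishii, {\sl On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995), 101--120.

\bibitem{Ka} A. Kasue, {\sl Ricci curvature, geodesics and some geometric properties of Riemannian manifolds with boundary}, J. Math. Soc. Japan 35 (1983), 117--131.

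\bibitem{KW} W. R. Kelly and A. C. Wall, {\sl Holographic proof of the averaged null energy condition}, Phys. Rev. D 90 (2014), 106003.

\bibitem{LW} S. Lee and F. Wang, {\sl Rigidity of Poincar\'e-Einstein manifolds with flat Euclidean conformal infinity}, arXiv:2503.06062.

\bibitem{LQS} G. Li, J. Qing and Y. Shi, {\sl Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017), 4385--4413.

\bibitem{Lo} J. Loren, {\sl Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.

\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, {\sl A Poincar\'e-Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem{Ne} Z. Nehari, {\sl The Schwarzian derivative and schlicht functions}, Bull. Amer. Math. Soc. 55 (1949), 545--551.

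\bibitem{PSW} D. N. Page, S. Surya and E. Woolgar, {\sl Positive mass from holographic causality}, Phys. Rev. Lett. 89 (2002), 121301.

\bibitem{Q} J. Qing, {\sl On the rigidity for conformally compact Einstein manifolds}, Int. Math. Res. Not. 2003, no. 21, 1141--1153.

\bibitem{SY} R. Schoen and S.-T. Yau, {\sl Lectures on differential geometry}, International Press, 1994.

\bibitem{Wa} X. Wang, {\sl On conformally compact Einstein manifolds}, Math. Res. Lett. 8 (2001), 671--688.

\bibitem{WY} E. Witten and S.-T. Yau, {\sl Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999), 1635--1655.

\end{thebibliography}

\end{document}
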